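\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}\numberwithin{lemma}{section}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newtheorem*{conv}{Convention}

\newcommand{\K}{\mathrm{K}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\rA}{\mathsf{A}}
\newcommand{\rC}{\mathsf{C}}
\newcommand{\rD}{\mathsf{D}}
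\newcommand{\Dbar}{\overline{\Delta}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator*{\colim}{colim}

\title{On Gersten's conjecture for $\mathrm K_2$ of regular semilocal rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a regular semilocal domain with fraction field $F$. We prove Gersten's conjecture for $\K_2(A)$, with no restriction on the characteristic, the dimension or the ramification of $A$. In particular, $\K_2(A)$ is the subgroup of unramified elements of $\K_2(F)$. The conjecture is known to fail for $\K_3$, so it cannot be extended to the next degree. We deduce Bloch's formula in codimension two and the $\mathbb A^1$-invariance of $\cK_2$-cohomology for all regular Noetherian schemes. For local $A$ we also show that $\St(\Phi,A)$ embeds into $\St(\Phi,F)$ for every non-symplectic root system $\Phi$, and that the Gersten complex for $\K_3$ is exact at the two terms which follow $\K_3(A)$.
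\end{abstract}

\maketitle

\section{Introduction}

Many results on the $\K$-theory of regular rings are proved by passing to fields. For example, Lavrenov, Sinchuk and Voronetsky~\cite{LSV} obtain the $\mathbb A^1$-invariance of the unstable functor $\K_2(\Phi,-)$ from an injectivity theorem for the passage from a semilocal ring to its fraction field. Their argument uses a geometric presentation lemma, so the ring has to contain a field. No such lemma is available for ramified regular rings, and for these the injectivity has been an open question even for the stable $\K_2$. In this paper we settle this question.

Let us recall its precise form. Let $A$ be a regular semilocal domain with fraction field $F$, and let $X^{(c)}$ be the set of points of codimension $c$ of $X=\Spec A$. Quillen's coniveau spectral sequence $E_1^{c,q}=\bigoplus_{x\in X^{(c)}}\K_{-c-q}(k(x))\Rightarrow \K_{-c-q}(A)$ yields for each $n$ the \emph{Gersten complex}
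\begin{equation}\label{eq:gersten}
0\to \K_n(A)\to \K_n(F)\to\bigoplus_{x\in X^{(1)}}\K_{n-1}(k(x))\to\bigoplus_{y\in X^{(2)}}\K_{n-2}(k(y))\to\cdots,
\end{equation}
see~\cite[\S7.5]{Qu}. Gersten~\cite{Ger} conjectured that it is exact for every regular local ring. This is elementary for $n\le 1$.

\begin{conv}
All rings are commutative, and regular rings are Noetherian. We write $A_x$ for the local ring at $x$. For a reduced irreducible root system $\Phi$ we denote by $\K_2(\Phi,A)$ the kernel of the map from the Steinberg group $\St(\Phi,A)$ to the simply-connected Chevalley group $\G_{\rm sc}(\Phi,A)$.
\end{conv}

\begin{theorem}[Gersten's conjecture for $\K_2$]\label{thm:main}
For every regular semilocal domain $A$ with fraction field $F$ the sequence
\begin{equation}\label{eq:gersten2}
0\to \K_2(A)\to \K_2(F)\to\bigoplus_{x\in X^{(1)}}k(x)^\times\to\bigoplus_{y\in X^{(2)}}\ZZ\to 0
\end{equation}
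is exact.
\end{theorem}

Let $\cK_2$ be the Zariski sheaf associated with $\K_2$. Denote by $\mathrm{CH}^2(X)$ the cokernel of the divisor map $\bigoplus_{X^{(1)}}k(x)^\times\to\bigoplus_{X^{(2)}}\ZZ$.

\begin{corollary}\label{cor:bloch}
Let $X$ be a regular Noetherian scheme. Then
\[
\HH^2_{\rm Zar}(X,\cK_2)\cong \mathrm{CH}^2(X),\qquad
\HH^j_{\rm Zar}(X,\cK_2)\cong \HH^j_{\rm Zar}(\mathbb A^1_X,\cK_2)\ \text{ for all } j.
\]
\end{corollary}

Theorem~\ref{thm:main} has an unstable counterpart. Its injectivity assertion was proved in~\cite[Theorem~1.3]{LSV} for rings containing a field, when $\Phi=\rA_{\ge4}$, or $\Phi=\rD_{\geq7}$ and the characteristic is not $2$.

\begin{theorem}\label{thm:steinberg}
Let $A$ be as in Theorem~\ref{thm:main}, and let $\Phi$ have rank at least $2$ and not be of type $\rC$ (so $\mathsf B_2$ is excluded). If $\Phi$ is not simply-laced, assume that $A$ is additively generated by its units, which always holds for local $A$. Then $\K_2(\Phi,A)\cong\K_2(A)$, the homomorphism $\St(\Phi,A)\to\St(\Phi,F)$ is injective, and inside $\St(\Phi,F)$ one has
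\[\St(\Phi,A)=\bigcap_{x\in X^{(1)}}\St(\Phi,A_x).\]
\end{theorem}

Thus Corollary~\ref{cor:bloch} applies equally to the Zariski sheaf associated with $\K_2(\Phi,-)$, for every such $\Phi$. In degree three our method gives the following.

\begin{theorem}\label{thm:K3}
For every regular local ring $A$ with fraction field $F$ the sequence
\[
\K_3(A)\to \K_3(F)\to\bigoplus_{x\in X^{(1)}}\K_2(k(x))\to\bigoplus_{y\in X^{(2)}}k(y)^\times
\]
is exact.
\end{theorem}

Gersten's conjecture holds in all degrees for regular local rings containing a field, by the work of Quillen~\cite{Qu} and Panin~\cite{Pa}. In mixed characteristic, the case of $\K_2$ was settled by Dennis and Stein~\cite{DS} for discrete valuation rings and by van der Kallen~\cite{vdK} in dimension two. Bloch~\cite{Bl} and Gillet and Levine~\cite{GL} treated local rings which are essentially smooth over a discrete valuation ring. After tensoring with $\QQ$, the exactness of~\eqref{eq:gersten2} follows from Soul\'e's work on Adams operations~\cite{So}. For a recent discussion of this complex on regular models see~\cite[\S2]{KR}. To our knowledge, the integral statement was open for ramified regular local rings of dimension at least three.

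Recent counterexamples show that the ramified case really is different. The preprints~\cite{O3,O5} construct two-dimensional regular local rings for which $\K_n(A)\to\K_n(F)$ is not injective, with $n=3$ and $n=5$. So one cannot put a zero on the left in Theorem~\ref{thm:K3}. Feld~\cite{Fe} has found a two-dimensional regular local ring for which $\K_2(A)/3\to\K_2(F)/3$ is not injective. So Theorem~\ref{thm:main} is false with finite coefficients.

The proof rests on Theorem~\ref{thm:formal}, which derives exactness from four axioms on a functor with values in complexes. We apply it to the left Kan extensions of Bloch's cycle complexes from smooth $\ZZ$-algebras. These \emph{lisse} complexes come from the work of Elmanto and Morrow~\cite{EM} and Bouis~\cite{B1,B2}, and the idea of lifting a semilocal ring to a smooth one goes back to Hoobler~\cite{Ho}. Their local cohomology is bounded rationally by Adams operations, and modulo a prime by \'etale or syntomic cohomology. The second bound can be one degree too weak, as Feld's example reflects. It still shows that the remaining group is torsion-free, and the first bound shows that this group is torsion.

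The axiom that takes the most work concerns the residue characteristic. It is verified in Theorem~\ref{thm:semipurity}, by running an argument of Bhatt and Mathew~\cite[Proposition~5.2]{BM} in local cohomology. That theorem was known in weight one from \v{C}esnavi\v{c}ius and Scholze~\cite{CS}, and for semistable schemes from Sato~\cite{Sa}.

We do not treat the symplectic groups, nor the exactness of~\eqref{eq:gersten} for $n=3$ at the sum over $X^{(2)}$. The $\mathbb A^1$-invariance obtained here concerns the sheaf associated with $\K_2(\Phi,-)$. We make no claim about the groups $\K_2(\Phi,A[t])$ for ramified $A$.

\section{General formalism}

We work in the derived $\infty$-category $D$ of abelian groups, graded cohomologically. For $M\in D$ we write $M/\ell$ for the cone of multiplication by $\ell$. A functor on rings is \emph{finitary} if it commutes with filtered colimits.

Let $\mathcal F$ be a $D$-valued Zariski sheaf on a Noetherian scheme $X$ of finite dimension. For $x\in X$ put
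\[\RG_x(\mathcal F)=\fib\bigl(\mathcal F_x\to\RG(\Spec\mathcal O_{X,x}\setminus\{x\},\mathcal F)\bigr),\]
and denote the cohomology of this complex by $\HH^j_x(\mathcal F)$. The functor $\RG_x$ commutes with $-\otimes\QQ$. If all stalks of $\mathcal F$ lie in $D^{\ge m}$, then so does $\RG_x(\mathcal F)$. The finite filtration by codimension of supports gives a spectral sequence
\begin{equation}\label{eq:coniveau}
E_1^{c,q}=\bigoplus_{x\in X^{(c)}}\HH^{c+q}_x(\mathcal F)\ \Longrightarrow\ \HH^{c+q}(X,\mathcal F).
\end{equation}

\begin{theorem}\label{thm:formal}
Let $A$ be a regular semilocal domain with fraction field $F$, let $X=\Spec A$ and let $n\in\{2,3\}$. Let $L$ be a finitary functor from $A$-algebras to $D$, and let $\cL$ be the associated Zariski sheaf on $X$. Assume the following.
\begin{enumerate}[label=\textnormal{(A\arabic*)}]
\item\label{A1} $L(B)\in D^{\le n}$ whenever $B$ is $A$ or one of the local rings $A_x$, $x\in X$.
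\item\label{A2} $L\otimes\QQ$ satisfies Zariski descent on affine open subschemes of $X$. Moreover, $\RG_x(\cL\otimes\QQ)\in D^{\ge n+c}$ for $x\in X^{(c)}$ and $c\ge n-1$.
\item\label{A3} For each prime $\ell$ there are a finitary Zariski sheaf $\mathcal E_\ell$ and a map $L/\ell\to \mathcal E_\ell$ which identifies $L(B)/\ell$ with $\tau^{\le n}\mathcal E_\ell(B)$ for every $B$ as in~\ref{A1}.
\item\label{A4} $\RG_x(\mathcal E_\ell)\in D^{\ge n+c-1}$ for all $\ell$, $x\in X^{(c)}$ and $c\ge n-1$.
\end{enumerate}
For a localization $B$ of $A$ set $Q(B)=\Coker\bigl(\HH^nL(B)\to\HH^nL(F)\bigr)$. Then:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item The map $Q(A)\to\bigoplus_{x\in X^{(1)}}Q(A_x)$ is injective.
\item An element of $\bigoplus_{x\in X^{(1)}}Q(A_x)$ comes from $Q(A)$ provided that, for every $y\in X^{(2)}$, its projection to the sum over the points $x\in\Spec A_y$ comes from $Q(A_y)$.
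\item If $n=2$, then $\HH^jL(A)\to\HH^jL(F)$ is injective for $j=2$ and bijective for $j\le1$.
\end{enumerate}
\end{theorem}

We prove this after three lemmas. The last two assume the hypotheses of the theorem.

\begin{lemma}\label{lem:arith}
Let $M\in D$. If $M\otimes\QQ\in D^{\ge m}$ and $M/\ell\in D^{\ge m-1}$ for all primes $\ell$, then $M\in D^{\ge m}$.
\end{lemma}
\begin{proof}
Let $j<m$. The $\ell$-torsion of $\HH^j(M)$ is a quotient of $\HH^{j-1}(M/\ell)=0$, so $\HH^j(M)$ is torsion-free. It is also a torsion group, because $\HH^j(M)\otimes\QQ=0$.
\end{proof}

The stalk of $\cL$ at $x$ is $L(A_x)$. Hence~\ref{A3} gives a fibre sequence of Zariski sheaves
\begin{equation}\label{eq:trunc}
\cL/\ell\to \mathcal E_\ell\to\tau^{>n}\mathcal E_\ell .
\end{equation}

\begin{lemma}\label{lem:local}
If $x\in X^{(c)}$ and $c\ge n-1$, then $\RG_x(\cL)\in D^{\ge n+\min(c,3)}$.
\end{lemma}
\begin{proof}
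Put $m=n+\min(c,3)$. By~\eqref{eq:trunc}, $\RG_x(\cL)/\ell$ is an extension of $\RG_x(\mathcal E_\ell)$ by $\RG_x(\tau^{>n}\mathcal E_\ell)[-1]$. The first complex lies in $D^{\ge n+c-1}$ by~\ref{A4}, and the second lies in $D^{\ge n+2}$. So $\RG_x(\cL)/\ell\in D^{\ge m-1}$. By~\ref{A2} we have $\RG_x(\cL)\otimes\QQ\in D^{\ge m}$. Now apply Lemma~\ref{lem:arith}.
\end{proof}

\begin{lemma}\label{lem:global}
The map $\HH^jL(A)\to\HH^j(X,\cL)$ is bijective for $j\le n+1$. In particular, $\HH^{n+1}(X,\cL)=0$.
\end{lemma}
\begin{proof}
Let $M$ be the cone of $L(A)\to\RG(X,\cL)$. Then $M\otimes\QQ=0$ by~\ref{A2}. Consider the maps
\[L(A)/\ell\to\RG(X,\cL/\ell)\to \mathcal E_\ell(A).\]
The cone of the composite lies in $D^{\ge n+1}$ by~\ref{A3}. The cone of the second map lies in $D^{\geq n+1}$ by~\eqref{eq:trunc}. Since $M/\ell$ is the fibre of the map between these cones, it lies in $D^{\ge n+1}$ as well. Lemma~\ref{lem:arith} gives $M\in D^{\ge n+2}$, which is the first assertion. The second follows from~\ref{A1}.
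\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
We use~\eqref{eq:coniveau} for $\cL$. One has $E_1^{0,n}=\HH^nL(F)$. For $x\in X^{(1)}$ the punctured spectrum of $A_x$ is $\Spec F$, so~\ref{A1} gives $\HH^{n+1}_x(\cL)=Q(A_x)$. Thus $E_1^{1,n}=\bigoplus_{X^{(1)}}Q(A_x)$. By Lemma~\ref{lem:local},
\[
E_1^{c,q}=0\quad\text{if } c\ge2,\ c+q\le n+1,\qquad\text{or if } c\ge3,\ c+q\le n+2.
\]
Therefore the differentials $d_r$ with $r\ge2$ vanish on $E_r^{0,n}$ and on $E_r^{1,n}$.

It follows that $\HH^n(X,\cL)$ surjects onto $E_2^{0,n}$. By Lemma~\ref{lem:global} this is assertion (a).

It also follows that $E_2^{1,n}=E_\infty^{1,n}$. This group is a subquotient of $\HH^{n+1}(X,\cL)=0$. Let $a\in E_1^{1,n}$ be as in (b). The component of $d_1a$ at $y\in X^{(2)}$ can be computed on $\Spec A_y$, where $a$ is a boundary. Hence $d_1a=0$, so $a$ is a boundary on $X$. This proves (b).

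Finally, let $n=2$. Then $\RG_x(\cL)\in D^{\ge3}$ at every point $x$ except the generic one. So the fibre of $\RG(X,\cL)\to L(F)$ lies in $D^{\ge3}$, and (c) follows from Lemma~\ref{lem:global}.
\end{proof}

\section{Proof of the main results}

\subsection{Semilocal rings of smooth $\ZZ$-schemes}
For local rings the next proposition is due to Bloch~\cite{Bl} and to Gillet and Levine~\cite{GL}. We need it for semilocal rings, which may have several residue characteristics. We therefore include a proof, which follows the method of Quillen and of Gillet and Levine.

\begin{proposition}\label{prop:smooth}
Let $P$ be the semilocalization of a smooth $\ZZ$-algebra at finitely many primes. If $P$ is a domain, then~\eqref{eq:gersten2} is exact for $P$.
\end{proposition}
\begin{proof}
Let $\cM^r$ be the category of finitely generated $P$-modules with support of codimension $\ge r$. Call a proper closed subset $Y\subset\Spec P$ \emph{horizontal} if it contains no irreducible component of a closed fibre $\Spec(P/\ell)$. We first prove:
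\begin{equation}\label{eq:efface}
\text{if $Y$ is horizontal of codimension $\ge r+1$, then $\G_m(Y)\to\K_m(\cM^r)$ is zero for all $m$.}
\end{equation}

Write $P$ as the semilocal ring of points $x_1,\dots,x_s$ on an integral affine scheme $V$, smooth of relative dimension $d$ over $\ZZ$. Let $Z$ be the closure of $Y$ in $V$. It contains no component of a closed fibre of $V$. After shrinking $V$, a given class in $\G_m(Y)$ extends to a class $\alpha\in\G_m(Z)$. We may then specialize the $x_i$ to closed points of $V$, because $P$ is a localization of the resulting semilocal ring.

Let $O_i$ be the local ring at $x_i$ of the fibre of $V$ through $x_i$. It is regular of dimension $d$ and has finite residue field. The set $Z\cap\Spec O_i$ has dimension less than $d$. If $d=0$, then $Y$ is empty, so assume $d\ge1$. By prime avoidance, $O_i$ contains $d-1$ elements which form part of a regular system of parameters and cut $Z\cap\Spec O_i$ down to dimension $\le0$. These conditions depend only on the elements modulo a high power of the maximal ideal. So the Chinese remainder theorem provides $d-1$ functions on $V$ which satisfy them for all $i$. The corresponding map $V\to\mathbb A^{d-1}_\ZZ$ is smooth at the $x_i$, and its restriction to $Z$ is quasi-finite at those $x_i$ which lie in $Z$. Shrink $V$ so that both properties hold everywhere.

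Put $C=Z\times_{\mathbb A^{d-1}}\Spec P$. The projection $q\colon C\to Z$ is flat, and $C\to\Spec P$ is quasi-finite. The diagonal $\sigma\colon Y\to C$ is an effective Cartier divisor, being a localization of a section of a smooth relative curve. By Zariski's main theorem, $C$ is a dense open subscheme of a finite $P$-scheme $\overline C$. Since $\dim (Z\times_{\mathbb A^{d-1}}V)\le\dim Z+1$, the image of $\overline C$ in $\Spec P$ has codimension $\ge r$. Hence it is enough to show that $\sigma_*(\alpha|_Y)=0$ in $\G_m(\overline C)$.

The scheme $\sigma(Y)$ is finite over $P$, so it is closed in $\overline C$. It is a Cartier divisor there, disjoint from the reduced closed subscheme $C_\infty=\overline C\setminus C$. As $\overline C$ is semilocal, this divisor has a global equation $g$. Units of $C_\infty$ lift to units of $\overline C$, so we may assume that $g|_{C_\infty}=1$. Consider the localization sequence
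\[
\G_{m+1}\bigl(C\setminus\sigma(Y)\bigr)\xrightarrow{\ \partial\ }\G_m(Y)\oplus\G_m(C_\infty)\to\G_m(\overline C)
\]
and the class $\{g\}\cdot q^*\alpha$ in its first term. The first component of its boundary is $\pm\sigma^*q^*\alpha=\pm\alpha|_Y$. The second is a multiple of $\{g|_{C_\infty}\}\in\K_1(C_\infty)$, so it is zero. This proves~\eqref{eq:efface}.

Closed subsets of codimension $\ge2$ are horizontal. So $\K_m(\cM^{r+1})\to\K_m(\cM^r)$ is zero for $r\ge1$. For $r=0$, statement~\eqref{eq:efface} shows that $\K_m(P)$ embeds into $\K_m(\Lambda)$. Here $\Lambda$ is the semilocalization of $P$ at its generic point and at the finitely many generic points of its closed fibres.

The ring $\Lambda$ is a semilocal principal ideal domain. Let $k$ be its residue field at a nonzero prime. For $m\le2$ the group $\K_m(k)$ is generated by symbols, whose entries lift to units of $\Lambda$. Since $[k]=0$ in $\K_0(\Lambda)$, the projection formula shows that the transfer $\K_m(k)\to\K_m(\Lambda)$ is zero. Thus $\K_m(\Lambda)$ embeds into $\K_m$ of the fraction field, and $\K_m(\cM^1)\to\K_m(\cM^0)$ is zero for $m\le2$.

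The localization sequences of the pairs $\cM^{r+1}\subset\cM^r$ now break up into short exact sequences in the relevant degrees. These splice together to~\eqref{eq:gersten2}, as in~\cite[\S7, Proposition~5.6]{Qu}.
\end{proof}

\subsection{Lisse motivic complexes}
Let $\ZZ(n)$ be the Zariski sheafification of Bloch's cycle complex on smooth $\ZZ$-schemes. Let $\ZZ/\ell(n)^{\syn}$ be the syntomic complex of Bhatt and Lurie~\cite[\S8.4]{BL}. The latter is a finitary \'etale sheaf on all schemes, and it equals $\RG_{\text{\'et}}(-,\mu_\ell^{\otimes n})$ where $\ell$ is invertible. Functors on smooth algebras are extended to their localizations by filtered colimits. We use the following known facts.

\begin{enumerate}[label=\textnormal{(M\arabic*)}]
\item\label{M1} On smooth $\ZZ$-schemes the complexes $\ZZ(n)$ are functorial, and $\K$-theory has a functorial filtration $\K=\Fil^0\leftarrow\Fil^1\leftarrow\cdots$ with graded pieces $\ZZ(n)[2n]$. One has $\ZZ(0)=\ZZ$ and $\ZZ(1)=\mathbb G_m[-1]$. The stalks of $\ZZ(n)$ lie in $D^{\le n}$, and those of $\Fil^n$ are $n$-connective. At a point $x$ of codimension $c$ one has $\RG_x(\ZZ(n))=\ZZ(n-c)(k(x))[-2c]$, which is zero for $c>n$. See~\cite{Le}, \cite[\S\S3--4]{Ge}, \cite{Sp} and the summary in~\cite[\S3]{B1}. In particular, $\Fil^2=\tau_{\ge2}\K$ on stalks, and $\mathcal H^2(\ZZ(2))=\cK_2$.
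\item\label{M2} On smooth $\ZZ$-schemes there is a natural map $\ZZ(n)/\ell\to\ZZ/\ell(n)^{\syn}$ which identifies its source with the Zariski truncation $\tau^{\le n}$ of its target. See~\cite[Theorems~1.2 and~1.3]{Ge} with~\cite[Theorem~5.8]{BM}, or~\cite[Theorem~5.10]{B1} with~\cite[\S2.1]{B2}.
\item\label{M3} The functors $B\mapsto\tau_{\ge0}\K(B)$ and $B\mapsto\tau^{\le n}\bigl(\ZZ/\ell(n)^{\syn}(B)\bigr)$ on rings are left Kan extended from smooth $\ZZ$-algebras. See~\cite[Appendix~A]{EHKSY} and~\cite[Proposition~2.7 and its proof]{B2}.
\item\label{M4} On regular schemes of finite dimension there is a functorial decomposition of Zariski sheaves $\K\otimes\QQ=\bigoplus_n\QQ_{\rm B}(n)[2n]$ into Adams eigenspaces. At a point $x$ of codimension $c$ one has $\RG_x(\QQ_{\rm B}(n))=\QQ_{\rm B}(n-c)(k(x))[-2c]$. For a field $k$, the complex $\QQ_{\rm B}(i)(k)$ is $0$, $\QQ$ and $k^\times\otimes\QQ[-1]$ for $i<0$, $i=0$ and $i=1$ respectively. See~\cite{So} and~\cite[\S14.1, Theorem~14.4.1]{CD}. On smooth $\ZZ$-schemes $\QQ_{\rm B}(n)=\ZZ(n)\otimes\QQ$, see~\cite{Sp}.
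\end{enumerate}

The \emph{lisse motivic complex} of a ring $B$ is
\[L_n(B)=\colim_{S\to B}\ \ZZ(n)(S),\]
where $S$ runs over the smooth $\ZZ$-algebras mapping to $B$. The index category has finite coproducts, so it is sifted. The functor $L_n$ is finitary. By~\ref{M2} it has a natural map $L_n/\ell\to\ZZ/\ell(n)^{\syn}$.

For $S\to B$ let $S^\flat$ be the ring obtained from $S$ by inverting all elements that become units in $B$. If $B$ is semilocal, then $S^\flat$ is a finite product of rings as in Proposition~\ref{prop:smooth}. If $B$ is local, then so is $S^\flat$. For every functor $T$ on smooth algebras one has
\begin{equation}\label{eq:flat}
\colim_{S\to B}T(S)\simeq\colim_{S\to B}T(S^\flat).
\end{equation}
Indeed, $T\mapsto T((-)^\flat)$ is a localization functor on the category of diagrams. Its local objects are the diagrams which invert all arrows $S\to S[1/f]$ of the index category, and these include the constant diagrams.

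\begin{proposition}\label{prop:lisse}
\leavevmode
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item For a semilocal ring $B$ one has $L_2(B)\in D^{\le2}$ and $L_2(B)/\ell=\tau^{\le2}\ZZ/\ell(2)^{\syn}(B)$. There is a natural isomorphism $\HH^2L_2(B)\cong\K_2(B)$.
\item For a local ring $B$ one has $L_3(B)\in D^{\le3}$ and $L_3(B)/\ell=\tau^{\le3}\ZZ/\ell(3)^{\syn}(B)$. There is a natural exact sequence
\begin{equation}\label{eq:K3seq}
\HH^0L_2(B)\to\HH^3L_3(B)\to\K_3(B)\to\HH^1L_2(B)\to0 .
\end{equation}
\item For a regular ring $B$ of finite dimension one has $L_n(B)\otimes\QQ=\QQ_{\rm B}(n)(B)$.
\end{enumerate}
In \textnormal{(a)} and \textnormal{(b)} naturality is with respect to all ring homomorphisms.
\end{proposition}
\begin{proof}
(a) Let $P$ be as in Proposition~\ref{prop:smooth}. By~\ref{M1}, $\RG_x(\ZZ(2))\in D^{\ge3}$ at all non-generic points of $\Spec P$. Hence the sheaf $\tau^{\le1}\ZZ(2)$ on $\Spec P$ is constant. As $\Spec P$ is irreducible, this sheaf has no cohomology in degrees above $1$. Therefore
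\[\HH^{2+j}(P,\ZZ(2))=\HH^j_{\rm Zar}(\Spec P,\cK_2)\qquad(j\ge0).\]
Proposition~\ref{prop:smooth}, applied to the local rings of $P$, says that the Gersten complex is a flasque resolution of $\cK_2$. Applied to $P$ itself, it then shows that the right-hand side is $\K_2(P)$ for $j=0$ and vanishes for $j>0$. So $\ZZ(2)(P)\in D^{\le2}$, and its top cohomology is naturally $\K_2(P)$. Together with~\ref{M2} this gives $\ZZ(2)(P)/\ell=\tau^{\le2}\ZZ/\ell(2)^{\syn}(P)$.

Now take $P$ to be the factors of the rings $S^\flat$ and pass to the colimit, using~\eqref{eq:flat} and~\ref{M3}. We obtain the first two assertions, and an isomorphism of $\HH^2L_2(B)$ with the colimit of the abelian groups $\K_2(S^\flat)$.

On semilocal rings $\K_0=\HH^0(-,\ZZ)$ and $\K_1=\mathbb G_m$. The functor $\mathbb G_m$ is represented by a smooth affine scheme, and $\HH^0(-,\ZZ)$ is a filtered colimit of such functors. Sifted colimits of connective spectra are computed on underlying spaces. So the homotopy colimits of $\K_0(S^\flat)$ and $\K_1(S^\flat)$ are the discrete groups $\K_0(B)$ and $\K_1(B)$. By~\ref{M3} it follows that
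\begin{equation}\label{eq:Kge2}
\colim_{S\to B}\tau_{\ge2}\K(S^\flat)\simeq\tau_{\ge2}\K(B).
\end{equation}
Taking $\pi_2$ finishes the proof of (a).

(b) Here the rings $S^\flat$ are local, so the first two assertions follow from \ref{M1}--\ref{M3} and~\eqref{eq:flat}. Extend $\Fil^n$ to all rings by left Kan extension. By~\eqref{eq:flat}, $\Fil^n(B)$ is $n$-connective, and so $\pi_3\Fil^3(B)=\HH^3L_3(B)$. By~\eqref{eq:Kge2}, $\Fil^2(B)=\tau_{\ge2}\K(B)$. The sequence~\eqref{eq:K3seq} is part of the homotopy sequence of $\Fil^3(B)\to\Fil^2(B)\to L_2(B)[4]$.

(c) The spectrum $\K(B)$ is connective. By~\ref{M3} the map $\colim\K(S)\otimes\QQ\to\K(B)\otimes\QQ$ is an equivalence. By~\ref{M4} it is the direct sum of the maps $L_n(B)\otimes\QQ\,[2n]\to\QQ_{\rm B}(n)(B)[2n]$. So each of these is an equivalence.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:K3}}
Let $A$ be a regular semilocal domain. Take $n=2$, or take $n=3$ and assume that $A$ is local. We check the axioms of Theorem~\ref{thm:formal} for $L=L_n$ and $\mathcal E_\ell=\ZZ/\ell(n)^{\syn}$.

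Axioms~\ref{A1} and~\ref{A3} are contained in Proposition~\ref{prop:lisse}\,(a),\,(b). By part (c) of that proposition and~\ref{M4}, $L_n\otimes\QQ$ satisfies descent and
\[\RG_x(\cL\otimes\QQ)=\QQ_{\rm B}(n-c)(k(x))[-2c].\]
This complex is concentrated in degree $n+c$ for $c=n-1$ and for $c=n$, and it vanishes for $c>n$. This gives~\ref{A2}.

For~\ref{A4}, suppose first that $\ell$ is invertible in $A_x$. Gabber's absolute purity theorem~\cite{Fu} gives
\[\RG_x(\mathcal E_\ell)=\RG_{\text{\'et}}\bigl(k(x),\mu_\ell^{\otimes(n-c)}\bigr)[-2c]\in D^{\ge2c},\]
and $2c\ge n+c-1$ because $c\ge n-1$. If $\ell$ is the characteristic of $k(x)$, then $\RG_x(\mathcal E_\ell)\in D^{\ge n+c}$ by Theorem~\ref{thm:semipurity} below. Thus Theorem~\ref{thm:formal} applies.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $n=2$. By Proposition~\ref{prop:lisse}\,(a), Theorem~\ref{thm:formal}\,(c) says that $\K_2(A)\to\K_2(F)$ is injective. Moreover, $Q(B)=\Coker(\K_2(B)\to\K_2(F))$ for $B=A$ and for its local rings. For $x\in X^{(1)}$ the localization sequence identifies $Q(A_x)$ with $k(x)^\times$. So Theorem~\ref{thm:formal}\,(a) is the exactness at $\K_2(F)$.

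Let $y\in X^{(2)}$. In Quillen's spectral sequence for the two-dimensional ring $A_y$ there is no room for higher differentials at $E^{1,-2}$. So $E_2^{1,-2}$ is a subquotient of the kernel of $\K_1(A_y)\to\K_1(F)$, which is zero. Hence a cycle in $\bigoplus_{X^{(1)}}k(x)^\times$ is a boundary over every $A_y$. By Theorem~\ref{thm:formal}\,(b) it is a boundary over $A$.

It remains to see that the term $E_2^{2,-2}$ of Quillen's spectral sequence for $A$ vanishes. The only higher differential that can involve it starts at $E_2^{0,-1}=A^\times$. This group consists of permanent cycles, as it comes from $\K_1(A)$. So $E_2^{2,-2}$ is a subquotient of the kernel of $\K_0(A)\to\K_0(F)$, which is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K3}]
Let $B$ be a local ring of $A$. Theorem~\ref{thm:formal}\,(c), applied to $B$ and $L_2$, gives $\HH^jL_2(B)\cong\HH^jL_2(F)$ for $j=0,1$. Comparing the sequences~\eqref{eq:K3seq} for $B$ and $F$, we obtain an isomorphism
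\[
\Coker\bigl(\HH^3L_3(B)\to\HH^3L_3(F)\bigr)\cong\Coker\bigl(\K_3(B)\to\K_3(F)\bigr).
\]
The left-hand side is the group $Q(B)$ for $n=3$. If $x\in X^{(1)}$, the right-hand side for $B=A_x$ is $\K_2(k(x))$, by the localization sequence and the injectivity of $\K_2(A_x)\to\K_2(F)$. So Theorem~\ref{thm:formal}\,(a) gives the exactness at $\K_3(F)$.

For $y\in X^{(2)}$, the term $E_2^{1,-3}$ of Quillen's spectral sequence for $A_y$ is a subquotient of the kernel of $\K_2(A_y)\to\K_2(F)$. This kernel is zero by Theorem~\ref{thm:main}. So a cycle in $\bigoplus_{X^{(1)}}\K_2(k(x))$ is a boundary over every $A_y$, and Theorem~\ref{thm:formal}\,(b) finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bloch}]
By Theorem~\ref{thm:main}, the Gersten complex is a flasque resolution of $\cK_2$ on $X$ and on $\mathbb A^1_X$. This gives the first formula.

For the second, filter the Gersten complex of $\mathbb A^1_X$ by the codimension of the image point in $X$. The contribution of $x\in X^{(c)}$ to the graded complex is the Gersten complex of $\K_{2-c}$ on $\mathbb A^1_{k(x)}$, shifted by $c$. By the localization sequence for $k(x)[t]$, it is quasi-isomorphic to $\K_{2-c}(k(x))$ placed in degree $c$. Hence flat pullback from $X$ is a quasi-isomorphism of Gersten complexes.
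\end{proof}

\subsection{Steinberg groups}
We need a surjective stability statement for semilocal rings. It is essentially due to Stein~\cite{St}. The argument in the simply-laced case is the Gauss decomposition of~\cite{SSV}, carried out in the Steinberg group.

\begin{lemma}\label{lem:stab}
Let $A$ be a semilocal ring, and let $A$ and $\Phi$ satisfy the remaining assumptions of Theorem~\ref{thm:steinberg}. Choose a subsystem $\rA_2\subseteq\Phi$ of long roots. Then $\K_2(\rA_2,A)\to\K_2(\Phi,A)$ is surjective.
\end{lemma}
\begin{proof}
If $A$ is generated by its units, then $\K_2(\Phi,A)$ is generated by the Steinberg symbols attached to any fixed long root~\cite[Theorem~2.13]{St}. This settles that case.

Now let $\Phi$ be simply-laced. Let $X_\alpha\le\St(\Phi,A)$ be the root subgroups, and put $G_\alpha=\langle X_\alpha,X_{-\alpha}\rangle$ and $Z_\alpha=G_\alpha\cap\K_2(\Phi,A)$. For $\beta\ne\pm\alpha$, the group $X_\beta$ lies in a unipotent subgroup which is normalized by $G_\alpha$ and maps injectively to $\G_{\rm sc}(\Phi,A)$. So $Z_\alpha$ centralizes $X_\beta$. These $X_\beta$ generate the Steinberg group, hence $Z_\alpha$ is central. Conjugation by Weyl elements shows that $Z=Z_\alpha$ does not depend on $\alpha$. In particular, $Z$ lies in the image of $\K_2(\rA_2,A)$.

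Let $H$ be generated by $Z$ and the elements $h_\alpha(u)$, where $\alpha$ is simple and $u\in A^\times$. It normalizes every root subgroup. The elements $h_\alpha(u)h_\alpha(v)h_\alpha(uv)^{-1}$ and $[h_\beta(u),h_\alpha(v)]$ lie in $Z_\alpha$. So $H/Z$ embeds into the split maximal torus, that is, $H\cap\K_2(\Phi,A)=Z$. Since $A$ has stable rank one, the Gauss decomposition of $\mathrm{SL}_2(A)$ gives $G_\alpha\subseteq HX_\alpha X_{-\alpha}X_\alpha$ for simple $\alpha$.

Let $U^\pm$ be the two maximal unipotent subgroups. For simple $\alpha$ write $U^\pm=X_{\pm\alpha}U^\pm_\alpha$, where $U_\alpha^\pm$ is generated by the remaining root subgroups and is normalized by $G_\alpha$. Then
\[HU^+U^-U^+=HX_\alpha X_{-\alpha}X_\alpha\cdot U^+_\alpha U^-_\alpha U^+_\alpha,\]
and this set is stable under left multiplication by $G_\alpha$. The groups $G_\alpha$ with $\alpha$ simple generate $\St(\Phi,A)$, so the set is the whole group. Thus every element of $\K_2(\Phi,A)$ is conjugate to a product $hu^+u^-$ with $h\in H$ and $u^\pm\in U^\pm$. Uniqueness of decomposition in the big cell gives $u^\pm=1$ and $h\in Z$. Hence $\K_2(\Phi,A)=Z$.
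\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steinberg}]
Stability for semilocal rings gives $\K_2(\rA_2,A)\cong\K_2(A)$, see~\cite{ST}. Matsumoto's theorem~\cite[Theorem~5.10]{Ma} gives $\K_2(F)\cong\K_2(\rA_2,F)\cong\K_2(\Phi,F)$. So by Theorem~\ref{thm:main} the composite
\[\K_2(\rA_2,A)\to\K_2(\Phi,A)\to\K_2(\Phi,F)\]
is injective. The first arrow is surjective by Lemma~\ref{lem:stab}. Hence it is an isomorphism, and the second arrow is injective. As $\G_{\rm sc}(\Phi,A)$ embeds into $\G_{\rm sc}(\Phi,F)$, the map of Steinberg groups is injective too. The same holds for the rings $A_x$.

Let $w$ belong to $\St(\Phi,A_x)$ for all $x\in X^{(1)}$. Since $A$ is normal, the image of $w$ in $\G_{\rm sc}(\Phi,F)$ lies in $\G_{\rm sc}(\Phi,A)$. Since $A$ is semilocal, this group is generated by root elements. So after multiplying $w$ by an element of $\St(\Phi,A)$ we may assume that $w\in\K_2(\Phi,F)$. Then $w\in\bigcap_x\K_2(A_x)$, which equals $\K_2(A)$ by Theorem~\ref{thm:main}.
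\end{proof}

\section{Local syntomic cohomology of regular rings}

In this section we prove the result used above for axiom~\ref{A4}.

\begin{theorem}\label{thm:semipurity}
Let $(R,\fm)$ be a regular local ring of dimension $c$ and residue characteristic $p>0$. For every $i\ge1$ one has
\[\RG_\fm\bigl(\ZZ/p(i)^{\syn}\bigr)\in D^{\ge i+c}.\]
\end{theorem}

\subsection{Plan of the proof}
Choose a regular system of parameters $t_1,\dots,t_c$ of $R$. For a $D$-valued functor $T$ on the principal localizations of $R$, let $\RG_\fm(T)$ be the total fibre of the cube
\[J\longmapsto T\bigl(R[\,t_j^{-1}:j\in J\,]\bigr),\qquad J\subseteq\{1,\dots,c\}.\]
For Zariski sheaves this agrees with the earlier definition. Being a finite limit, $\RG_\fm$ commutes with all limits and colimits. We write $\depth T\ge m$ if $\RG_\fm(T)\in D^{\ge m}$. This condition is preserved by extensions, limits and filtered colimits.

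The case $p=0$ in $R$ is classical. For a localization $B$ of $R$, the complex $\ZZ/p(i)^{\syn}(B)$ is then $\RG_{\text{\'et}}(B,\Omega^i_{\log})[-i]$, see~\cite[Example~1.3]{BM}. It is computed by
\[\Omega^i_B\xrightarrow{\ C^{-1}-1\ }\Omega^i_B/d\Omega^{i-1}_B,\]
placed in degrees $i$ and $i+1$. Regarded as $B$-modules through Frobenius, both terms commute with localization and are flat. Flatness follows from the Cartier isomorphism for smooth $\mathbb F_p$-algebras, and from Popescu's theorem in general. So the local cohomology of each term is concentrated in degree $c$, and the theorem follows.

From now on $p\neq0$ in $R$, so $R/p$ is Cohen--Macaulay of dimension $c-1$. The generic fibre does not contribute to $\RG_\fm$, and it is obtained from syntomic cohomology by inverting a class $v_1$. We therefore have to bound the depth of the fibre of $v_1$. This fibre is built from complexes of $R$-modules. Their Tor-amplitude was bounded by Bhatt and Mathew, and a bound on Tor-amplitude gives a bound on depth.

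\subsection{Overview of prismatic cohomology}
We use absolute prismatic cohomology as in~\cite{BL,BM}, \emph{always reduced modulo $p$}. Thus $\Delta\{i\}$ denotes the Breuil--Kisin twisted prismatic cohomology modulo $p$, and $\Dbar\{i\}$ denotes its Hodge--Tate quotient by the prismatic ideal $I$. The Nygaard filtration of $\Delta\{i\}$ is written $\cN^{\ge m}\{i\}$. Its graded pieces do not depend on the twist, and we denote them by $\cN^m$. The divided Frobenius $\varphi_m\colon\cN^{\ge m}\{m\}\to\Delta\{m\}$ induces a map $\overline\varphi_m\colon\cN^m\to\Dbar\{m\}$. The syntomic cohomology of the $p$-completion is
\[T(i)=\fib\bigl(\varphi_i-\mathrm{can}\colon\cN^{\ge i}\{i\}\to\Delta\{i\}\bigr).\]
We need the following facts for the principal localizations $B$ of $R$.

\begin{enumerate}[label=\textnormal{(P\arabic*)}]
\item\label{P1} There is a class $v_1\in\HH^0\bigl(\ZZ/p(p-1)^{\syn}(\ZZ)\bigr)$ such that, naturally in $B$,
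\[
\fib\Bigl(\ZZ/p(i)^{\syn}(B)\to\RG_{\text{\'et}}(B[1/p],\mu_p^{\otimes i})\Bigr)\simeq\colim_k\ \fib\bigl(v_1^k\colon T(i)\to T(i+k(p-1))\bigr)(B).
\]
Indeed, by the gluing square which defines $\ZZ/p(i)^{\syn}$, the left-hand side depends only on the $p$-completion of $B$, see~\cite[\S8.4]{BL}. For the completion the formula is the \'etale comparison theorem~\cite[Theorem~8.5.1]{BL}, \cite[Theorem~5.1]{BM}.
\item\label{P2} The image of $v_1$ in $\Delta\{p-1\}$ generates $I\Delta\{p-1\}$. Hence the cofibre of $v_1\colon\Delta\{i\}\to\Delta\{i+p-1\}$ is $\Dbar\{i+p-1\}$. The class $v_1$ lifts to a class $\widetilde\theta$ in $\cN^{\ge p}\{p-1\}$. The image $\theta\in\cN^p$ of $\widetilde\theta$ is sent by $\overline\varphi_p$ to a unit of the graded ring $\bigoplus_{m\in\ZZ}\Dbar\{m\}$. See~\cite[\S2]{BM}.
\item\label{P3} The map $\overline\varphi_m$ is $B/p$-linear. Its source and target commute with localization of $B$, because they are built from exterior powers of the cotangent complex~\cite[\S\S4.7, 5.5]{BL}. Regular rings are \emph{$F$-smooth}~\cite[Definition~4.1, Theorem~4.15]{BM}. For our $B$ this gives that the fibre of $\overline\varphi_m$ has Tor-amplitude in degrees $\ge m+2$ over $B/p$, and that the Nygaard filtrations are complete.
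\end{enumerate}

All these functors are obtained by descent from $p$-torsion-free quasiregular semiperfectoid rings. On such rings the complexes $\cN^{\ge m}\{i\}$ are submodules of the discrete module $\Delta\{i\}$, and $v_1$ acts injectively. The cofibres formed below are therefore ordinary quotients on such rings. So each factorization of maps that we use can be checked on elements, and then descends.

\subsection{Proof of Theorem~\ref{thm:semipurity}}

\begin{lemma}\label{lem:theta}
For $m\ge0$ one has
\[\depth\fib(\overline\varphi_m)\ge m+c+1,\qquad \depth\cofib(\theta\colon\cN^m\to\cN^{m+p})\ge m+c.\]
\end{lemma}
\begin{proof}
Put $W_m=\fib(\overline\varphi_m)$. Since $W_m$ commutes with localization,
\[\RG_\fm(W_m)=W_m(R)\otimes^{\mathbb L}_{R/p}\HH^{c-1}_\fm(R/p)[1-c].\]
By~\ref{P3} this lies in $D^{\ge(m+2)+(c-1)}$, which is the first inequality. By~\ref{P2}, multiplication by $\theta$ is compatible with an equivalence $\Dbar\{m\}\simeq\Dbar\{m+p\}$. So its fibre is the fibre of a map $W_m\to W_{m+p}$, and has depth $\ge m+c+1$. The second inequality follows.
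\end{proof}

\begin{lemma}\label{lem:v1}
For $i\ge1$ and $j=i+p-1$ one has $\depth\fib\bigl(v_1\colon T(i)\to T(j)\bigr)\ge i+c$.
\end{lemma}
\begin{proof}
For $m\ge j$ put
\[Q^m=\cofib\bigl(\widetilde\theta\colon\cN^{\ge m-p}\{i\}\to\cN^{\ge m}\{j\}\bigr).\]
By~\ref{P3}, $Q^m$ has a complete filtration with graded pieces $\cofib(\theta\colon\cN^{m'-p}\to\cN^{m'})$ for $m'\ge m$. Lemma~\ref{lem:theta} gives $\depth Q^m\ge m-p+c$. In particular,
\begin{equation}\label{eq:Q}
\depth Q^j\ge i+c-1,\qquad\depth Q^{j+1}\ge i+c.
\end{equation}

Let $M=\cofib(v_1\colon\cN^{\ge i}\{i\}\to\cN^{\ge j}\{j\})$. Multiplication by $v_1$ commutes with $\varphi$ and with $\mathrm{can}$. So by~\ref{P2},
\[\cofib\bigl(v_1\colon T(i)\to T(j)\bigr)=\fib\bigl(\varphi_j-\mathrm{can}\colon M\to\Dbar\{j\}\bigr).\]
We examine the two maps separately.

The class $v_1$ sends $\cN^{\ge i}\{i\}$ into $\cN^{\ge j+1}\{j\}$, which gives a fibre sequence $Q^{j+1}\to M\to\cN^j$. The map $\varphi_j\colon M\to\Dbar\{j\}$ is the composite of $M\to\cN^j$ and $\overline\varphi_j$. So its fibre is an extension of $\fib(\overline\varphi_j)$ by $Q^{j+1}$. By Lemma~\ref{lem:theta} and~\eqref{eq:Q}, this fibre has depth $\ge i+c$. Thus $\varphi_j$ is bijective on $\HH^s_\fm$ for $s\le i+c-2$.

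Since $j-p=i-1$, the map $\mathrm{can}\colon M\to\Dbar\{j\}$ factors through $Q^j$. By~\eqref{eq:Q} it is zero on $\HH^s_\fm$ for $s\le i+c-2$.

Hence $\varphi_j-\mathrm{can}$ is bijective on $\HH^s_\fm$ for $s\le i+c-2$, and its fibre has depth $\ge i+c-1$. This fibre is the cofibre of $v_1$. So the fibre of $v_1$ has depth $\ge i+c$.
\end{proof}

We can now finish the proof. Since $p\in\fm$, the punctured spectrum of $R$ contains $\Spec R[1/p]$. Therefore $\RG_\fm$ annihilates the functor $B\mapsto\RG_{\text{\'et}}(B[1/p],\mu_p^{\otimes i})$. By~\ref{P1},
\[
\RG_\fm\bigl(\ZZ/p(i)^{\syn}\bigr)\simeq\colim_k\ \RG_\fm\Bigl(\fib\bigl(v_1^k\colon T(i)\to T(i+k(p-1))\bigr)\Bigr).
\]
The fibre of $v_1^k$ is an iterated extension of fibres of maps $v_1\colon T(i')\to T(i'+p-1)$ with $i'\ge i$. Each of these has depth $\ge i+c$ by Lemma~\ref{lem:v1}. So the colimit lies in $D^{\ge i+c}$, and Theorem~\ref{thm:semipurity} is proved. \qed

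\end{document}
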